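\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\ip}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
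\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Stability of Thomson's vortex polygons\\ in the Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the linear stability of regular polygons of $N$ small identical vortices as solutions of the planar Euler equations. The cores may be patches, or may have any nonincreasing, compactly supported profile that is constant near the centre. The polygon is linearly stable modulo rotations if and only if $N\le7$. The case $N=7$ is not decided by the point vortex model, and a formal expansion by Dhanak predicted instability. The proof reduces the linearized equation to a $2N\times2N$ matrix. The deformation of the cores adds a positive multiple of the squared strain to Kirchhoff's Hamiltonian, and this term splits the multiple eigenvalue $0$ of the heptagon along the imaginary axis. For the nonlinear equation we obtain instability if $N\ge8$, and stability over polynomially long times if $N\le7$.
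\end{abstract}

\section{Introduction}

The motion of a planar ideal fluid is governed by the Euler equations. If $\omega$ is the vorticity divided by $2\pi$ and the coordinates rotate with angular velocity $\Omega$, they read
\begin{equation}\label{euler}
\partial_t\omega+J\nabla\Psi_\omega\cdot\nabla\omega=0,\qquad
\Psi_\omega=G\omega+\frac\Omega2|x|^2,
\end{equation}
where $G\omega(x)=-\int\log|x-x'|\,\omega(x')\,dx'$ and $J(x_1,x_2)=(x_2,-x_1)$. Bounded, compactly supported data have a unique global solution \cite{Yu,MP}, which conserves
\[
E(\omega)=\frac12\int\omega\,G\omega+\frac\Omega2\int|x|^2\omega .
\]
When $\omega$ concentrates to unit masses at points $z_1,\ldots,z_N$, equation \eqref{euler} turns into Kirchhoff's system
\begin{equation}\label{kirchhoff}
\dot z_j=J\nabla_{z_j}H_0(z),\qquad
H_0(z)=-\sum_{j<k}\log|z_j-z_k|+\frac\Omega2\sum_j|z_j|^2,
\end{equation}
on the set $\cF_N\subset\R^{2N}$ of configurations without collisions.

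The best known equilibrium of \eqref{kirchhoff} is the regular $N$-gon. Its stability analysis was begun by Thomson \cite{Th}. Havelock \cite{Ha} showed that the linearization is stable for $N\le6$, unstable for $N\ge8$, and degenerate for $N=7$. Cabral and Schmidt \cite{CS} and Kurakin and Yudovich \cite{KY} proved that higher order terms make the point vortex heptagon stable. Because of the degeneracy, this conclusion is sensitive to changes of the model. For example, an arbitrarily small positive curvature of the surface destroys it, see \cite{MT}.

In a fluid the vortices have finite size, so the question arises which polygons are stable for \eqref{euler}. Rotating polygons of small vortex patches were constructed by Turkington \cite{Tu}, see also \cite{Wa,Ga,HW}. Dritschel \cite{Dr} studied rings of two to eight patches numerically. Dhanak \cite{Dh} used an asymptotic expansion for small patches and concluded that the ring is stable for $N<7$ and unstable for $N\ge7$.

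The closest rigorous results are those of Wan \cite{Wa} and of Long, Wang and Zeng \cite{LWZ}. For patches near a nondegenerate point vortex equilibrium, they separate the slow motion of the centres from the fast oscillation of the boundaries. In \cite{LWZ}, which treats bounded domains, the slow part agrees with the linearized point vortex system up to an error of the order of the core radius $\eps$, and the stability of continuous cores is left open. This theory does not reach the heptagon, which is degenerate and whose stability is decided by terms of order $\eps^4$. Dolce and Donati \cite{DD} recently controlled viscous polygons for long times. Their solutions have $N$-fold symmetry, which excludes the critical modes.

In this paper we settle the linear stability problem for small cores. The polygon is stable exactly for $N\le7$, both for patches and for smooth cores. For $N=7$ this is the opposite of the conclusion in \cite{Dh}. The finite size even improves the stability of the heptagon, since it replaces the Jordan blocks of the critical modes by slow oscillations.

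The reason is that each core deforms in the strain of the others. This deformation is well known, see \cite{MZS,Dh} for patches and \cite{Gal,DD} for Gaussian cores. We show that it leads to a reduced energy $H_0+\chi\eps^4W+O(\eps^5)$, where $W$ is the sum of the squared strains and the profile enters only through a constant $\chi>0$. We then prove that the Hessian of the reduced energy controls the linearized Euler equation, however degenerate this Hessian may be.

The results are stated in Section~\ref{sec:results}. Section~\ref{sec:prelim} contains the finite-dimensional computations and the properties of a single core. We construct the reduced energy in Section~\ref{sec:reduced} and apply it to the linearized equation in Section~\ref{sec:linear}. Section~\ref{sec:nonlinear} treats the nonlinear equation.

\section{Statement of results}\label{sec:results}

We fix $N\ge2$ and a \emph{profile}, that is, a nonincreasing function $Q:[0,\infty)\to[0,\infty)$ which has compact support, is constant near $0$, and satisfies $\int_{\R^2}Q(|y|)\,dy=1$. No continuity is required. Let $\mu=-Q'$, a finite positive measure. We choose $0<s_0<s_1$ with $\supp\mu\subset(s_0,s_1)$, identify $\R^2$ with $\C$, and write the points of the annulus $A=\{s_0<|y|<s_1\}$ as $y=se^{i\theta}$.

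Let $P$ be the operator that subtracts the mean with respect to $\theta$, and set
\[
\cW=PW^{2,4}(A),\qquad X_0=PL^2(d\theta\,d\mu(s)),\qquad X=X_0^N .
\]
The scalar products of $L^2(d\theta\,d\mu)$ and of its $N$th power are denoted by $\ip{\cdot,\cdot}$, and the norms by $\|\cdot\|$.

A small $\xi\in\cW$ describes a deformed core as follows. Put
\[
\varphi^\xi(se^{i\theta})=\sqrt{s^2+2\xi(se^{i\theta})}\;e^{i\theta},\qquad
\omega^\xi=\int\mathbf 1_{D^\xi_s}\,d\mu(s),
\]
where $D_s^\xi$ is the domain enclosed by the curve $\theta\mapsto\varphi^\xi(se^{i\theta})$. This domain has area $\pi s^2$, so $\omega^\xi$ is a rearrangement of $\omega^0=Q(|\cdot|)$. For $z\in\cF_N$, small $\xi\in\cW^N$ and small $\eps>0$ we consider
\begin{equation}\label{ansatz}
\omega=\sum_j\omega_j,\qquad
\omega_j(x)=\eps^{-2}\omega^{\xi_j}\Big(\frac{x-z_j}{\eps}\Big),
\end{equation}
and abbreviate $\varphi_j=\varphi^{\xi_j}$, $\Phi_j=z_j+\eps\varphi_j$. With $z$ kept fixed, the contours $\theta\mapsto\Phi_j(se^{i\theta})$ move with the fluid if and only if
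\begin{equation}\label{contour}
\eps^2\partial_t\xi_j=\partial_\theta(\Psi_\omega\circ\Phi_j).
\end{equation}
We call \eqref{ansatz} a \emph{crystal} if every $\Psi_\omega\circ\Phi_j$ is independent of $\theta$ on $A$. A crystal is a stationary solution of \eqref{euler}, hence a rigidly rotating Euler flow.

The linearization of \eqref{contour} at a crystal is
\begin{equation}\label{lin}
\partial_t\zeta=\cA\zeta:=\eps^{-2}\partial_\theta\cL\zeta,\qquad
(\cL\zeta)_j=P\big(-b_j\zeta_j+V_\zeta\circ\Phi_j\big),
\end{equation}
where
\[
b_j=-\frac{\partial_s(\Psi_\omega\circ\Phi_j)}{s+\partial_s\xi_j},\qquad
V_\zeta(x)=-\sum_k\ip{\log|x-\Phi_k|,\zeta_k}.
\]
The space $X$ consists of all area preserving displacements of the contours; no symmetry is imposed. For the crystals below, $\cA$ with domain $\{\zeta:\partial_\theta\cL\zeta\in X\}$ generates a strongly continuous group on $X$.

\begin{definition}\label{def:stable}
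a) A crystal is \emph{spectrally stable} if the spectrum of $\cA$ lies in $i\R$.

b) Let $\zeta_{\rm rot}\in X$ be the infinitesimal rotation of the crystal about the origin. The crystal is \emph{linearly stable} if it is spectrally stable and there is $C$ with
\[
\dist\big(e^{t\cA}\zeta,\R\zeta_{\rm rot}\big)\le C\|\zeta\|\qquad\text{for all }t\in\R,\ \zeta\in X .
\]
\end{definition}

A drift along $\zeta_{\rm rot}$ has to be allowed, because the angular velocity depends on the size of the configuration. Our general result involves the functions
\[
\sigma_j(z)=\sum_{k\ne j}\frac1{(z_j-z_k)^2}\in\C,\qquad W(z)=\sum_j|\sigma_j(z)|^2 .
\]
Here $|\sigma_j|$ is the rate of strain that the other point vortices produce at $z_j$.

\begin{theorem}\label{thm:general}
There is a constant $\chi>0$, depending only on $Q$, with the following property. Let $\cK\subset\R\times\cF_N$ be compact. For small $\eps$ and $(\Omega,z)$ near $\cK$ there is a smooth function $H_\eps(z)$ of $(\eps,\Omega,z)$, invariant under rotations and permutations, such that
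\begin{equation}\label{expansion}
H_\eps=H_0+\chi\eps^4W+O(\eps^5)
\end{equation}
together with all derivatives in $(\Omega,z)$. If $\eps>0$ is small, $(\Omega,z)\in\cK$ and $\nabla H_\eps(z)=0$, then the following holds with $S=\nabla^2H_\eps(z)$.
\begin{enumerate}[a)]
\item There is a crystal whose cores have centroids $z_j$ and shapes $\xi_j=O(\eps^2)$.
\item If $S\ge0$, this crystal is spectrally stable.
\item If $S\ge0$ and $\ker S=\R Jz$, it is linearly stable.
\end{enumerate}
\end{theorem}

For regular polygons this leads to our main result.

\begin{theorem}\label{thm:polygon}
For every $N\ge2$, every profile and all small $\eps>0$ there is an $N$-fold symmetric crystal $\omega_*$ with centroids $e^{2\pi ij/N}$ and angular velocity
\[
\Omega=\frac{N-1}2+\frac{(N-1)^2(N-5)^2}{36}\,\chi\eps^4+O(\eps^5),
\]
which has the following properties.
\begin{enumerate}[a)]
\item If $N\le7$, then $\omega_*$ is linearly stable.
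\item If $N=7$, the four nonzero eigenvalues of $\cA$ that tend to $0$ with $\eps$, counted with multiplicity, have the form $\pm i\sqrt{336\chi}\,\eps^2+O(\eps^3)$.
\item If $N\ge8$, then $\cA$ has an eigenvalue whose real part is bounded below by a positive constant independent of $\eps$.
\end{enumerate}
\end{theorem}

\begin{example}
The profile $Q=\pi^{-1}\mathbf 1_{[0,1)}$ gives vortex patches of area $\pi\eps^2$. In this case $\chi=\frac14$, see \eqref{chi}. The critical modes of the heptagon then oscillate with frequency $2\sqrt{21}\,\eps^2+O(\eps^3)$.
\end{example}

The same threshold appears in the nonlinear equation. Fix $s_2$ with $\max\supp\mu<s_2<s_1$, and let $D_{j,s}=z_j+\eps D_s^{\xi_j}$. We call an initial vorticity \emph{admissible} if it is a sum of $N$ terms, the $j$th of which is a measurable rearrangement of the $j$th core of $\omega_*$ and vanishes outside $D_{j,s_2}$.

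\begin{theorem}\label{thm:nonlinear}
Let $\omega_*$ be as in Theorem~\ref{thm:polygon}, with $\eps$ small and fixed. There are $c,C>0$ such that the following holds for all small $\delta>0$.
\begin{enumerate}[a)]
\item If $N\le7$, every solution of \eqref{euler} with admissible datum and $\|\omega(0)-\omega_*\|_{L^1}\le\delta$ satisfies
\[
\|\omega(t)-\omega_*\|_{L^1}\le C\delta^{1/2}(1+t)\qquad\text{for }0\le t\le\delta^{-1/20}.
\]
\item If $N\ge8$, there is a solution with admissible datum and $\|\omega(0)-\omega_*\|_{L^1}\le C\delta$ which, at some time $0<t\le C|\log\delta|$, has $L^1$ distance at least $c$ from every rotated and translated copy of $\omega_*$.
\end{enumerate}
\end{theorem}

We do not claim nonlinear stability for all times. Our results also say nothing about cores of moderate size, for which further instabilities were found in \cite{Dr}.

We end this section with a consequence for any number of vortices.

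\begin{corollary}
For every $N\ge2$, every profile and all small $\eps>0$ there is a spectrally stable crystal with $N$ cores.
\end{corollary}

\begin{proof}
Let $\Omega=1$. Then $H_0\to+\infty$ at collisions and at infinity, so the set $\{H_0\le\min H_0+1\}$ is compact. By \eqref{expansion}, the minimum of $H_\eps$ over this set is attained in its interior. Theorem~\ref{thm:general}~b) applies at that point.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

The matrix $J$ acts componentwise on $\R^{2N}$. Pairings with vector valued functions are also taken componentwise; for instance $\ip{y,\zeta}\in\R^2$. Spaces are complexified when spectra are considered. Up to the end of Section~\ref{sec:linear}, constants and $O$-terms are uniform for small $\eps$ and $(\Omega,z)\in\cK$.

\subsection{The point vortex polygon}

Let $\varrho=e^{2\pi i/N}$ and $z^0_j=\varrho^j$, with indices modulo $N$. In this subsection $w=\varrho^l$ runs through the $N$th roots of unity other than $1$. For $0\le m\le N$ we have
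\[
\Lambda_m:=\sum_w\frac{1-w^m}{|1-w|^2}
=\frac12\sum_w|1+w+\dots+w^{m-1}|^2=\frac{m(N-m)}2 .
\]
We extend $\Lambda_m$ periodically. These numbers are the eigenvalues, on the modes $(\varrho^{mj})_j$, of the real symmetric matrix
\[
(\Lambda u)_j=\sum_{l=1}^{N-1}\frac{u_j-u_{j+l}}{|1-\varrho^l|^2}.
\]
Averaging over a period in $m$ gives $\sum_w|1-w|^{-2}=(N^2-1)/12$. Since $w(1-w)^{-2}=-|1-w|^{-2}$, it follows that
\begin{equation}\label{tau}
\tau_k:=\sum_w\frac{w^k}{(1-w)^2}=\Lambda_{k-1}-\frac{N^2-1}{12}.
\end{equation}
In particular $\varrho^{2j}\sigma_j(z^0)=\tau_0=-(N-1)(N-5)/12$.

We write displacements of $z^0$ as $v_j=\varrho^ju_j$, where $u_j=\alpha_j+i\beta_j$ has radial part $\alpha_j$ and tangential part $\beta_j$. We also put
\[
t_{jl}=\frac{v_j-v_{j+l}}{z_j^0-z_{j+l}^0}=\frac{u_j-wu_{j+l}}{1-w}.
\]
The following formula is Havelock's \cite{Ha}.

\begin{lemma}\label{lem:havelock}
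For $\Omega=(N-1)/2$ we have
\[
\nabla^2H_0(z^0)[v,v]=\alpha\cdot(N-1-\Lambda)\alpha+\beta\cdot\Lambda\beta .
\]
\end{lemma}

\begin{proof}
The left side equals $\Omega|u|^2+\frac12\re\sum_{j,l}t_{jl}^2$. The identity
\[
t_{jl}^2=-\frac{(u_j-u_{j+l})^2}{|1-w|^2}+\frac{u_j^2-wu_{j+l}^2}{1-w}
\]
gives $\frac12\sum_{j,l}t_{jl}^2=\sum_j\big(\frac{N-1}2u_j^2-u_j(\Lambda u)_j\big)$. Now take real parts.
\end{proof}

For $N=7$ we have $\Lambda_3=\Lambda_4=6=N-1$, so the radial modes $3$ and $4$ lie in the kernel. The next computation decides what happens to them.

\begin{lemma}\label{lem:52}
Let $N=7$ and $u_j=\varrho^{3j}+\varrho^{-3j}$. Then $\nabla^2W(z^0)[v,v]=52|v|^2$.
\end{lemma}

\begin{proof}
By \eqref{tau}, $(\tau_{-2},\tau_{-1},\tau_0,\tau_1,\tau_2,\tau_3)=(2,1,-1,-4,-1,1)$. Moreover,
\[
t_{jl}=\varrho^{3j}(1+w+w^2+w^3)-\varrho^{-3j}(w^{-1}+w^{-2}).
\]
For real $h\to0$ we expand
\begin{align*}
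\varrho^{2j}\sigma_j(z^0+hv)&=\sum_l\frac{1-2ht_{jl}+3h^2t_{jl}^2}{(1-w)^2}+O(h^3)\\
&=-1+h\sigma_j'+h^2\sigma_j''+O(h^3).
\end{align*}
The first coefficient is
\[
\sigma_j'=-2(\tau_0+\tau_1+\tau_2+\tau_3)\varrho^{3j}+2(\tau_{-1}+\tau_{-2})\varrho^{-3j}
=10\varrho^{3j}+6\varrho^{-3j}.
\]
Its mean over $j$ vanishes, and the mean of $|\sigma_j'|^2$ is $136$. Only the mixed term of $t_{jl}^2$ contributes to the mean of $\sigma_j''$, which is therefore
\[
-6(\tau_{-2}+2\tau_{-1}+2\tau_0+2\tau_1+\tau_2)=42 .
\]
Hence $W(z^0+hv)=7\big(1+(136-84)h^2\big)+O(h^3)$. Since $|v|^2=14$, the claim follows.
\end{proof}

\subsection{A single core}

For small $\xi\in\cW$, $\zeta\in X_0$ and $y\in\bar A$ define
\[
K^\xi\zeta(y)=-\ip{\log|\varphi^\xi(y)-\varphi^\xi|,\zeta}.
\]
The kernel is bounded by $C(1+|\log|\theta-\theta'||)$, where $|\theta-\theta'|$ is the distance on the circle. Thus $K^\xi:X_0\to C(\bar A)$ is bounded. Since $\cW\subset C^1(\bar A)$, the kernel of $K^\xi-K^0$ is uniformly $O(\|\xi\|_\cW)$.

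We will use the following fact twice. The logarithmic potential of a bounded density on one of our contours has gradient bounded by $C(1+|\log\dist(\cdot,\text{contour})|)$, uniformly in $s$. Integration with respect to $\mu$ shows that
\begin{equation}\label{layer}
K^0\zeta\in W^{1,4}(A)\quad\text{and}\quad V_\zeta\in W^{1,4}_{\rm loc}(\R^2)\qquad\text{for bounded }\zeta .
\end{equation}

The angular velocity of the undeformed core is
\[
b_0(s)=-\frac{\partial_sG\omega^0}{s}=\frac\pi{s^2}\int\min(s,s')^2\,d\mu(s')>0 .
\]
We set $L=b_0-K^0$. The next lemma is a form of the classical fact that a monotone vortex maximizes the energy among its rearrangements, compare \cite{WP,GS}.

\begin{lemma}\label{lem:L}
The operator $L$ is bounded and self-adjoint on $X_0$. Its kernel is spanned by the coordinate functions $y_1,y_2$, and $\ip{L\zeta,\zeta}\ge c\|\zeta\|^2$ if $\ip{y,\zeta}=0$.
\end{lemma}

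\begin{proof}
By the Fourier series of the logarithm, $L$ acts on $f(s)e^{\pm im\theta}$, $m\ge1$, as $L_m=b_0-K_m$, where
\[
K_mf(s)=\frac\pi m\int\Big(\frac{\min(s,s')}{\max(s,s')}\Big)^mf(s')\,d\mu(s').
\]
Expanding the square, one checks that for real $f$
\[
\int fL_1f\,d\mu=\frac\pi2\iint\min(s,s')^2\Big(\frac{f(s)}s-\frac{f(s')}{s'}\Big)^2d\mu(s)\,d\mu(s').
\]
This vanishes for $f=s$, and it is at least $c\min_{a\in\R}\int(f-as)^2d\mu$. In particular $K_1\le b_0$. For $m\ge2$ we deduce
\[
\int fK_mf\,d\mu\le\frac1m\int|f|\,K_1|f|\,d\mu\le\frac1m\int b_0f^2\,d\mu,
\]
so that $L_m\ge b_0/2$.
\end{proof}

The constant of Theorem~\ref{thm:general} is
\begin{equation}\label{chi}
\chi=\frac\pi8\int s^2\,L_2^{-1}(s^2)\,d\mu(s)>0 .
\end{equation}
For the patch we have $\mu=\pi^{-1}\delta_1$ and $L_2=\frac12$, hence $\chi=\frac14$.

\begin{lemma}\label{lem:smooth}
The map $\xi\mapsto\psi(\xi)=(G\omega^\xi)\circ\varphi^\xi$ is smooth from a neighbourhood of $0$ in $\cW$ to $W^{2,4}(A)$, and
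\[
D\psi(\xi)\zeta=\frac{\partial_s\psi(\xi)}{s+\partial_s\xi}\,\zeta+K^\xi\zeta .
\]
In particular $D\psi(0)=-L$.
\end{lemma}

\begin{proof}
Extend $\xi$ by a bounded linear operator to a $W^{2,4}$ function supported in $\{s_0/2\le|y|\le2s_1\}$. Then $\varphi=\varphi^\xi$ is a $C^1$ diffeomorphism of the plane that preserves rays, and $\omega^\xi=\omega^0\circ\varphi^{-1}$. The function $\psi=(G\omega^\xi)\circ\varphi\in W^{2,4}_{\rm loc}$ satisfies
\[
-\Div(a\nabla\psi)=2\pi\omega^0\det D\varphi,\qquad a=\det D\varphi\,(D\varphi)^{-1}(D\varphi)^{-T}.
\]
Consequently
\[
\psi-\frac1{2\pi}G\Div\big((a-I)\nabla\psi\big)=G(\omega^0\det D\varphi),
\]
because the difference of the two sides is harmonic and vanishes at infinity.

On the disc of radius $3s_1$ the space $W^{1,4}$ is an algebra, and $G:L^4\to W^{2,4}$ is bounded. Thus the right side depends smoothly on $\xi$ in $W^{2,4}$. The operator on the left is the identity of $W^{2,4}$ plus a term that is smooth in $\xi$ and has norm $O(\|\xi\|_\cW)$. Inverting it proves the smoothness.

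The derivative can now be computed pointwise. In polar coordinates one finds
\begin{equation}\label{variation}
D_\xi\Big(\int h\,\omega^\xi\Big)\zeta=\ip{h\circ\varphi^\xi,\zeta}
\end{equation}
for continuous $h$. By the bound on the kernel, this also holds for $h=-\log|y-\cdot|$, continuously in $y\ne0$. This gives the term $K^\xi\zeta$. The other term comes from the radial displacement $\zeta/|\varphi^\xi|$ of the point of evaluation, since $|\varphi^\xi|\,\partial_s|\varphi^\xi|=s+\partial_s\xi$.
\end{proof}

\begin{lemma}\label{lem:iso}
The map $(\zeta,p)\mapsto(-L\zeta-p\cdot y,\ip{y,\zeta})$ is an isomorphism of $\cW\times\R^2$.
\end{lemma}

\begin{proof}
The map is bounded by Lemma~\ref{lem:smooth}. Let $(g,a)\in\cW\times\R^2$. By Lemma~\ref{lem:L}, the equations $-L\zeta-p\cdot y=g$ and $\ip{y,\zeta}=a$ have a unique solution in $X_0\times\R^2$. Put $h=g+p\cdot y$. The only extension of $\zeta$ that solves the first equation on all of $A$ is
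\[
\zeta=(K^0\zeta-h)/b_0 .
\]
It is continuous on $\bar A$ and has mean zero in $\theta$. By \eqref{layer} it lies in $W^{1,4}(A)$. Near $\partial A$ it is of class $W^{2,4}$, because $b_0$ and $K^0\zeta$ are smooth there.

For the interior regularity put $u=\zeta/s$ and $f=-sb_0=\partial_sG\omega^0$. The function $f$ is negative and Lipschitz on $\bar A$, and $fu=h-K^0\zeta$. With the measure $\nu=2\pi s\,d\theta\,d\mu$ we have
\[
\Delta f=s^{-2}f+\nu,\qquad\Delta(fu)=\Delta h+u\nu .
\]
The terms containing $\nu$ cancel in
\[
\Div(f^2\nabla u)=f\Delta(fu)-fu\Delta f=f\Delta h-s^{-2}f^2u .
\]
Hence $\Delta u\in L^4(A)$, and $u\in W^{2,4}_{\rm loc}(A)$.
\end{proof}

\section{The reduced energy}\label{sec:reduced}

We may assume that $\cK$ is invariant under rotations and permutations. For $\omega$ as in \eqref{ansatz} we have $\Psi_\omega\circ\Phi_j=-\log\eps+\psi(\xi_j)+U_j\circ\varphi_j$, where
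\[
U_j(y)=\frac\Omega2|z_j+\eps y|^2-\sum_{k\ne j}\int\log|z_j-z_k+\eps(y-y')|\,\omega^{\xi_k}(y')\,dy'.
\]
We prescribe the centroids by means of multipliers $p_j\in\R^2$ and solve
\begin{equation}\label{EL}
P\big(\psi(\xi_j)+U_j\circ\varphi_j-p_j\cdot\varphi_j\big)=0,\qquad
\int y\,\omega^{\xi_j}\,dy=0,\qquad j=1,\ldots,N .
\end{equation}

\begin{lemma}\label{lem:shapes}
For small $|\eps|$ and $(\Omega,z)$ near $\cK$, system \eqref{EL} has a unique small solution $(\xi,p)$. It depends smoothly on $(\eps,\Omega,z)$, and
\[
\xi_j=\eps^2\xi_j^{(2)}+O(\eps^3),\qquad
\xi_j^{(2)}=\tfrac12L_2^{-1}(s^2)\re(\sigma_je^{2i\theta})\quad\text{in }X_0 .
\]
\end{lemma}

\begin{proof}
The left sides of \eqref{EL} define a smooth map into $(\cW\times\R^2)^N$, also for $\eps\le0$. At $\eps=0$ the functions $U_j$ are constant, so $(\xi,p)=0$ is a solution. There the derivative with respect to $(\xi,p)$ consists of $N$ copies of the isomorphism of Lemma~\ref{lem:iso}. Hence the implicit function theorem applies.

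For $d\in\C\setminus\{0\}$ we have
\begin{equation}\label{log}
-\log|d+\eps y|=-\log|d|-\eps\re\frac yd+\frac{\eps^2}2\re\frac{y^2}{d^2}+O(\eps^3).
\end{equation}
Since each $\omega^{\xi_k}$ has mass $1$ and centroid $0$, this gives
\[
U_j(y)=\text{const}+\eps\nabla_{z_j}H_0\cdot y+\frac{\eps^2}2\big(\Omega|y|^2+\re(\sigma_jy^2)\big)+O(\eps^3).
\]
The linear term is absorbed by $p_j$, so $\xi=O(\eps^2)$. At order $\eps^2$, the projection $P$ removes the radial term and we obtain $L\xi_j^{(2)}=\frac12\re(\sigma_jy^2)$.
\end{proof}

Write $E(z,\xi)$ for the energy of \eqref{ansatz}, and $\xi(z)$ for the solution just found. By the mean value property, $E(z,0)-H_0(z)$ does not depend on $z$. We define
\[
H_\eps(z)=H_0(z)+E(z,\xi(z))-E(z,0).
\]
The term $-\frac N2\log\eps$ in $E$ cancels, so $H_\eps$ is smooth up to $\eps=0$. By uniqueness, $\xi(z)$ is equivariant and $H_\eps$ is invariant under rotations and permutations.

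\begin{proposition}\label{prop:reduced}
The expansion \eqref{expansion} holds, and $p=\eps\nabla H_\eps(z)$.
\end{proposition}

\begin{proof}
Let $e(\xi_j)=\frac12\int\omega^{\xi_j}G\omega^{\xi_j}$. By \eqref{variation}, $De(\xi_j)\zeta=\ip{\psi(\xi_j),\zeta}$. Therefore
\[
e(\xi_j)-e(0)=-\frac{\eps^4}2\ip{L\xi_j^{(2)},\xi_j^{(2)}}+O(\eps^5).
\]
We expand the remaining terms of $E$ by \eqref{log}. Since masses and centroids are fixed, their contribution to $E(z,\xi)-E(z,0)$ is
\begin{multline*}
\frac{\eps^2}2\sum_j\int\big(\Omega|y|^2+\re(\sigma_jy^2)\big)(\omega^{\xi_j}-\omega^0)\,dy+O(\eps^3\|\xi\|_{\cW^N})\\
=\eps^4\sum_j\ip{L\xi_j^{(2)},\xi_j^{(2)}}+O(\eps^5).
\end{multline*}
By \eqref{chi}, $\frac12\ip{L\xi_j^{(2)},\xi_j^{(2)}}=\chi|\sigma_j|^2$. This proves \eqref{expansion}. The remainder is $\eps^5$ times a smooth function, so the expansion may be differentiated.

By \eqref{variation} and \eqref{EL}, $D_\xi E\,\zeta=\sum_jp_j\cdot\ip{\varphi_j,\zeta_j}$. This vanishes for $\zeta=D_z\xi\,v$, as one sees by differentiating the constraint in \eqref{EL}. Since $\int\omega_j\nabla G\omega_j=0$, we conclude that
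\[
\nabla_{z_j}H_\eps=\int\omega_j\nabla(\Psi_\omega-G\omega_j)=\int\omega_j\nabla\Psi_\omega .
\]
The function $\Psi_\omega-\eps^{-1}p_j\cdot x$ is constant on each $\partial D_{j,s}$, so its gradient has integral zero over $D_{j,s}$. The last integral thus equals $p_j/\eps$.
\end{proof}

At a critical point of $H_\eps$ we have $p=0$, and \eqref{EL} says that $\omega$ is a crystal. This proves part a) of Theorem~\ref{thm:general}.

\section{Application to the linearized equation}\label{sec:linear}

Let $z$ be a critical point of $H_\eps$ with Hessian $S$. Let $\omega$ be the corresponding crystal and $\Psi=\Psi_\omega$. By Lemma~\ref{lem:smooth} and \eqref{variation}, the operator $\cL$ in \eqref{lin} is the derivative of $\big(P(\Psi_\omega\circ\Phi_j)\big)_j$ with respect to $\xi$. It is bounded and self-adjoint on $X$. We have $b_j=b_0+O(\eps)$ in $W^{1,4}(A)$, and the kernels that couple different cores are constant up to $O(\eps)$. Hence
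\begin{equation}\label{Lclose}
\cL=-\diag(L,\ldots,L)+O(\eps).
\end{equation}
Since $\Psi$ is constant on the contours, $\nabla\Psi$ is normal to them. Comparing radial components gives
\begin{equation}\label{gradPsi}
\nabla\Psi\circ\Phi_j=-\eps^{-1}b_jJ\partial_\theta\varphi_j .
\end{equation}

\subsection{Adapted coordinates}

Define $B:X\to\R^{2N}$ and $T:\R^{2N}\to X$ by
\[
(B\zeta)_j=\eps\ip{\varphi_j,\zeta_j},\qquad(Tv)_j=\eps^{-1}v_j\cdot J\partial_\theta\varphi_j .
\]
Thus $B\zeta$ is the displacement of the centroids, and $Tv$ translates the $j$th core by $v_j$. The adjoint of $B$ is $(B^*v)_j=\eps P(v_j\cdot\varphi_j)$. We put $Y=\ker B$ and $\xi'=D_z\xi(z)$. By \eqref{EL} and Lemma~\ref{lem:shapes}, $\xi'$ maps into $Y$ and has norm $O(\eps^2)$.

\begin{lemma}\label{lem:exact}
We have $BT=I$ and $\cL(T+\xi')=B^*S$.
\end{lemma}

\begin{proof}
The divergence theorem on the domains $D_{j,s}$ gives
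\[
\ip{h\circ\Phi_j,(Tv)_j}=\int\omega_j\,v_j\cdot\nabla h .
\]
Linear functions $h$ yield $BT=I$. The choice $h=-\log|x-\cdot|$, justified by approximation, yields $V_{Tv}=-\sum_kv_k\cdot\nabla G\omega_k$. By \eqref{gradPsi}, $-b_j(Tv)_j=v_j\cdot\nabla\Psi\circ\Phi_j$. When these terms are added, the self-interaction cancels:
\[
(\cL Tv)_j=P\Big[\Big(\Omega\,v_j\cdot x+\sum_{k\ne j}(v_j-v_k)\cdot\nabla G\omega_k\Big)\circ\Phi_j\Big].
\]
The right side is the derivative of $P(U_j\circ\varphi_j)$ with respect to $z$ in the direction $v$, at fixed $\xi$. Now differentiate the first equation in \eqref{EL} with respect to $z$. By Proposition~\ref{prop:reduced} we have $p=0$ and $D_zp=\eps S$, so the result is $\cL Tv+\cL\xi'v=B^*Sv$.
\end{proof}

We identify $X$ with $\R^{2N}\times Y$ by writing
\[
\zeta=(T+\xi')v+u,\qquad v=B\zeta,\quad u\in Y .
\]
The following estimates refer to the norm $(|v|^2+\|u\|^2)^{1/2}$, which for each $\eps$ is equivalent to $\|\zeta\|$. By Lemma~\ref{lem:exact}, the form $\ip{\cL\cdot,\cdot}$ is block diagonal:
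\begin{equation}\label{blockL}
\ip{\cL\zeta,\zeta}=Sv\cdot v-\ip{\cL_Yu,u}.
\end{equation}
The operator $\cL_Y$ on $Y$ is uniformly bounded and satisfies $\cL_Y\ge c>0$. This follows from \eqref{Lclose} and Lemma~\ref{lem:L}, because $\ip{y,u_j}=O(\eps^2)\|u\|$ for $u\in Y$.

On $X$ the operator $\partial_\theta$ is skew-adjoint and has a bounded inverse. Let $\Theta=\eps^2\partial_\theta^{-1}$, so that $\cA=\Theta^{-1}\cL$. The definitions give $\Theta T=B^*J^{-1}$. Therefore
\[
\ip{\Theta\zeta,\tilde\zeta}=J^{-1}v\cdot\tilde v+\ip{\Theta(\xi'v+u),\xi'\tilde v+\tilde u},
\]
and this form has the block matrix
\begin{equation}\label{blockTheta}
\begin{pmatrix}J^{-1}+O(\eps^6)&O(\eps^4)\\O(\eps^4)&O(\eps^2)\end{pmatrix}.
\end{equation}

We can now check that $\cA$ generates a group; see \cite{LZ} for a general theory of such operators. If $a>|S|$, then $\cL_-=\cL-aB^*B$ is negative definite by \eqref{blockL}. Hence $\partial_\theta\cL_-$ is skew-adjoint for the equivalent scalar product $-\ip{\cL_-\cdot,\cdot}$. The operator $\partial_\theta B^*B$ is bounded, since $\varphi_j\in C^1$. Thus $\cA$ is a bounded perturbation of a generator. The same decomposition shows that
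\begin{equation}\label{adjoint}
\cA^*=-\eps^{-2}\cL\partial_\theta\quad\text{with domain }\{\gamma\in X:\partial_\theta\gamma\in X\}.
\end{equation}
The group conserves $\ip{\cL\zeta,\zeta}$, because $\ip{\cL\zeta,\partial_\theta\cL\zeta}=0$ on the domain of $\cA$.

\subsection{The slow subspace}

For patches near nondegenerate equilibria, splittings of the following kind appear in \cite{Wa,LWZ}. The new point is that $S$ occurs as an exact factor in \eqref{factor}.

\begin{proposition}\label{prop:slow}
For small $\eps$ there is a spectral projection $\Pi$ of $\cA$ with the following properties.
\begin{enumerate}[a)]
\item On $\ker\Pi$ the form $-\ip{\cL\cdot,\cdot}$ is coercive and the group is bounded. The spectrum there is imaginary and disjoint from the unit disc.
\item The range of $\Pi$ is a graph $\{(v,\Gamma v):v\in\R^{2N}\}$. On it, $\cA$ acts by $v\mapsto Mv$, where
\begin{equation}\label{factor}
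M=\big(J+O(\eps^6)\big)S,\qquad\|\Gamma v\|\le C\eps^4|Sv| .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $r_*\ge|S|+1$ independently of $\eps$. For $|\lambda|=r_*$, the form of $\cL-\lambda\Theta$ has the matrix $\diag(S-\lambda J^{-1},-\cL_Y)+O(\eps^2)$, which is uniformly invertible. So $\lambda$ lies in the resolvent set of $\cA$, and
\[
(\cA-\lambda)^{-1}=(\cL-\lambda\Theta)^{-1}\Theta=\diag\big((JS-\lambda)^{-1},0\big)+O(\eps^2).
\]
The Riesz projection for the disc $|\lambda|<r_*$ is therefore $\Pi=\diag(I,0)+O(\eps^2)$.

On $\ker\Pi$ we have $|v|\le C\eps^2\|u\|$, so \eqref{blockL} is negative definite there. The group is unitary for the corresponding scalar product, and a) follows.

The range of $\Pi$ is the graph of a linear map $\Gamma=O(\eps^2)$. It lies in the domain of $\cA$ and is invariant, so $\cA(v,\Gamma v)=(Mv,\Gamma Mv)$ for some matrix $M$. By \eqref{blockL} and \eqref{blockTheta}, the two components of the identity $\cL=\Theta\cA$ read
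\[
Sv=\big(J^{-1}+O(\eps^6)\big)Mv,\qquad-\cL_Y\Gamma v=O(\eps^4)Mv,
\]
where the $O$-terms are linear operators. This gives \eqref{factor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general} b) and c)]
Let $S\ge0$. Then $|Sv|^2\le|S|\,Sv\cdot v$. By \eqref{factor}, the conserved form on the range of $\Pi$ satisfies
\[
\tfrac12Sv\cdot v\le Sv\cdot v-\ip{\cL_Y\Gamma v,\Gamma v}\le Sv\cdot v
\]
for small $\eps$. Along a solution of $\dot v=Mv$ we thus have $Sv(t)\cdot v(t)\le2Sv(0)\cdot v(0)$. In particular $|\dot v(t)|\le C|v(0)|$, so
\begin{equation}\label{lineargrowth}
|e^{tM}|\le C(1+|t|).
\end{equation}
Together with Proposition~\ref{prop:slow}~a), this proves b).

If $\ker S=\R Jz$, the same estimate bounds the distance of $v(t)$ from $\R Jz$ by $C_\eps|v(0)|$. By \eqref{factor}, $\Gamma Jz=0$. By the equivariance of $\xi(z)$, the vector $(T+\xi')Jz$ spans $\R\zeta_{\rm rot}$. This proves c).
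\end{proof}

\subsection{The splitting of the eigenvalue $0$}

\begin{proof}[Proof of Theorem~\ref{thm:polygon}]
The map $(z_j)\mapsto(\varrho^{-1}z_{j+1})$ fixes $z^0$ and preserves $H_\eps$. Together with the rotation invariance, this shows that $\nabla H_\eps(z^0)$ is a real multiple of $z^0$. Since $W$ is homogeneous of degree $-4$, the factor is
\[
\frac1N\,z^0\cdot\nabla H_\eps(z^0)=\Omega-\frac{N-1}2-4\chi\tau_0^2\eps^4+O(\eps^5).
\]
The implicit function theorem provides a value of $\Omega$, with the stated expansion, for which the factor vanishes. The resulting crystal is $N$-fold symmetric by equivariance.

In the coordinates $(\alpha_j,\beta_j)$, both $J$ and $S$ commute with the cyclic shift. On the Fourier mode $m$, the Hessian $S$ therefore acts by a Hermitian $2\times2$ matrix $S_m$, with $S_{-m}=\overline{S_m}$. Lemma~\ref{lem:havelock} and \eqref{expansion} give
\[
S_m=\diag(N-1-\Lambda_m,\Lambda_m)+O(\eps^4).
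\]
The block $S_0$ has the exact null vector that corresponds to $Jz^0$. Its other eigenvalue is close to $N-1$.

If $N\le6$, then $0<\Lambda_m\le N^2/8<N-1$ for $0<m<N$. These blocks are positive definite, and Theorem~\ref{thm:general}~c) applies.

If $N=7$, the same argument covers $m=1,2,5,6$. The blocks $S_3$ and $S_4$ have the same upper left entry, namely $Sv\cdot v/|v|^2$ for the vector $v$ of Lemma~\ref{lem:52}. This lemma contributes $52\chi\eps^4$ to the entry, and the shift of $\Omega$ contributes $4\chi\eps^4$. Hence
\[
S_3=\begin{pmatrix}56\chi\eps^4+O(\eps^5)&O(\eps^4)\\O(\eps^4)&6+O(\eps^4)\end{pmatrix},
\qquad\det S_3=336\chi\eps^4+O(\eps^5).
\]
Thus $S_3$ and $S_4$ are positive definite, and Theorem~\ref{thm:general}~c) applies again. This proves a).

For $m=3,4$ the matrix $JS_m$ has trace $O(\eps^4)$ and determinant $\det S_3$. Its eigenvalues are therefore $\pm i\sqrt{336\chi}\,\eps^2+O(\eps^3)$. The matrix $JS_0$ is nilpotent, and the eigenvalues of the other blocks stay away from $0$. By \eqref{factor}, $M$ has the same characteristic polynomial as $S^{1/2}JS^{1/2}+O(\eps^6)$. Since $S^{1/2}JS^{1/2}$ is skew-symmetric, the eigenvalues of $M$ differ from those of $JS$ by $O(\eps^6)$. Of the two eigenvalues of size $O(\eps^6)$, one is $0$ because $MJz^0=0$. The other is then real, and so vanishes by spectral stability. This proves b).

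If $N\ge8$ and $m=\lfloor N/2\rfloor$, then $\Lambda_m\ge(N^2-1)/8>N-1$. As $\eps\to0$, an eigenvalue of $M$ tends to $\sqrt{\Lambda_m(\Lambda_m-N+1)}>0$. This proves c).
\end{proof}

\begin{remark}
The decisive number is $56=136-84+4$. The term $136$ comes from the first order change of the strain, and accounts for the adjustment of the shapes to the displacement of the centres. Without it the sign would be negative. We have not located the origin of the discrepancy with \cite{Dh}.
\end{remark}

\section{Nonlinear stability and instability}\label{sec:nonlinear}

From now on $\eps$ is small and fixed, and constants may depend on it. Let $\Psi=\Psi_{\omega_*}$. We will show that the energy controls a perturbation up to $2N$ coordinates, and that these coordinates follow the matrix $M$.

\subsection{An energy estimate}

Let $\cR$ be defined like the set of admissible vorticities, with $s_1$ in place of $s_2$. By the layer cake formula, every $\omega\in\cR$ has the form
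\[
\omega=\eps^{-2}\sum_j\int\mathbf 1_{F_{j,s}}\,d\mu(s),\qquad F_{j,s}\subset D_{j,s_1},\quad|F_{j,s}|=|D_{j,s}| .
\]
Put $\eta=\omega-\omega_*$. For $s\in\supp\mu$ we describe a point $z_j+\eps re^{i\theta}$ by $\theta$ and $n=\frac12(r^2-|\varphi_j(se^{i\theta})|^2)$. Then $\eps^{-2}dx=dn\,d\theta$. The function $\kappa_j(s,\theta,n)=\mathbf 1_{F_{j,s}}-\mathbf 1_{D_{j,s}}$ is either $0$ or the sign of $n$. We define
\[
\zeta_j=\int\kappa_j\,dn,\qquad m_j=\int|\kappa_j|\,dn,\qquad d^2=-\int\Psi\eta .
\]
The equality of the areas gives $\zeta\in X$.

Up to a constant, $\Psi(z_j+\eps\,\cdot)$ is $C^1$ close to the strictly decreasing radial function $G\omega^0$. Let $\Psi_{j,s}$ be the value of $\Psi$ on $\partial D_{j,s}$. Then $(\Psi_{j,s}-\Psi)/n$ lies between two positive constants on $D_{j,s_1}$, and tends uniformly to $b_j$ as $n\to0$. In particular
\begin{equation}\label{d}
d^2=\sum_j\iiint|\Psi_{j,s}-\Psi|\,|\kappa_j|\,dn\,d\theta\,d\mu
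\end{equation}
is comparable to $\sum_j\iiint|n||\kappa_j|$. For fixed $(s,\theta)$, treating the two signs of $n$ separately, we obtain
\begin{equation}\label{ray}
\zeta_j^2\le2\int|n||\kappa_j|\,dn,\qquad m_j^2\le4\int|n||\kappa_j|\,dn .
\end{equation}
Consequently
\begin{equation}\label{L1}
\|\eta\|_{L^1}+\|m\|\le Cd,\qquad d^2\le C\|\eta\|_{L^1}.
\end{equation}
If $h$ is locally H\"older continuous with exponent $\frac12$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{holder}
\Big|\int h\eta-\sum_j\ip{h\circ\Phi_j,\zeta_j}\Big|\le C_h\sum_j\iiint|n|^{1/2}|\kappa_j|\le C_hd^{3/2}.
\end{equation}

The next lemma passes from the second variation to arbitrary rearrangements, in the spirit of Wan and Pulvirenti \cite{WP}.

\begin{lemma}\label{lem:coercive}
If $\omega\in\cR$ and $d$ is small, then
\[
|E(\omega)-E(\omega_*)|\le Cd^2,\qquad
d^2\le C\big(|B\Pi\zeta|^2+|E(\omega)-E(\omega_*)|\big).
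\]
\end{lemma}

\begin{proof}
We have $E(\omega)-E(\omega_*)=-d^2+\frac12\int\eta G\eta$. For small $a>0$ we split the kernel of $G$ as
\[
-\log|x-x'|=-\log\max(|x-x'|,a)+\log^+\frac a{|x-x'|}.
\]
The second part couples only points near the same core. We claim that it contributes at most $(Ca+o(1))d^2$ to $\int\eta G\eta$ in absolute value, as $d\to0$.

On the discs $|x-z_j|<\eps s_0/2$ we have $|n|\ge c$, so $|\eta|$ has mass $O(d^2)$ there. Pairs with a point in these discs thus contribute at most $Cd^2\|\eta\|_{L^2}=o(d^2)$. For the other pairs, $|x-x'|\ge c|\theta-\theta'|$. Young's inequality in $\theta$ bounds their contribution by $Ca\|m\|^2$. This proves the claim, and the first estimate follows from \eqref{L1}.

Suppose that the second estimate fails. Then there is a sequence with $0<d\to0$, $B\Pi\zeta=o(d)$ and $E(\omega)-E(\omega_*)=o(d^2)$. We may assume that $\zeta/d$ converges weakly in $X$ to some $\zeta_\infty$. Since $B$ is injective on the range of $\Pi$, we have $\Pi\zeta_\infty=0$.

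By \eqref{L1} and \eqref{holder}, the measures $\eta/d$ are bounded and converge weakly to the measure $h\mapsto\sum_j\ip{h\circ\Phi_j,\zeta_{\infty,j}}$. We pass to the limit in the continuous part of the kernel and then let $a\to0$. This gives
\begin{equation}\label{two}
2=\lim d^{-2}\int\eta G\eta=\ip{\cL\zeta_\infty,\zeta_\infty}+\ip{b\zeta_\infty,\zeta_\infty},
\end{equation}
where $(b\zeta)_j=b_j\zeta_j$. In particular $\zeta_\infty\ne0$.

Let $\tilde\zeta_j=\int_{|n|\le\sqrt d}\kappa_j\,dn$. Then $|\tilde\zeta_j|\le m_j$, and $\zeta-\tilde\zeta=O(d^{3/2})$ in $L^1(d\theta\,d\mu)$. So $\tilde\zeta/d$ also converges weakly to $\zeta_\infty$. By \eqref{d}, and by \eqref{ray} for the truncated $\kappa_j$, we have $d^2\ge(\frac12-o(1))\ip{b\tilde\zeta,\tilde\zeta}$. Hence $\ip{b\zeta_\infty,\zeta_\infty}\le2$. Now \eqref{two} yields $\ip{\cL\zeta_\infty,\zeta_\infty}\ge0$, which contradicts Proposition~\ref{prop:slow}~a).
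\end{proof}

\subsection{The slow coordinates}

\begin{lemma}\label{lem:q}
There is a compactly supported $g\in W^{1,4}(\R^2,\R^{2N})$ such that $q=\int g\eta$ satisfies $|q-B\Pi\zeta|\le Cd^{3/2}$ on $\cR$. Along solutions of \eqref{euler} in $\cR$ we have
\[
|\dot q-Mq|\le Cd^{5/4}.
\]
\end{lemma}

\begin{proof}
Write $B\Pi\zeta=\ip{\gamma,\zeta}$ with $\gamma\in X^{2N}$. Since $B\Pi\cA=MB\Pi$, we have $\cA^*\gamma=M\gamma$. By \eqref{adjoint}, the function $f=\partial_\theta\gamma$ lies in $X^{2N}$ and satisfies
\begin{equation}\label{adjeq}
P(b_jf_j-V_f\circ\Phi_j)=\eps^2M\gamma_j .
\end{equation}
Let $R_jh=(h-\bar h)/b_j$, where $\bar h(s)$ is the mean of $h$ in $\theta$ with weight $1/b_j$. Then \eqref{adjeq} is equivalent to
\[
f_j=R_j\big(V_f\circ\Phi_j+\eps^2M\partial_\theta^{-1}f_j\big).
\]
The operators $R_j$ and $\partial_\theta^{-1}P$ act separately for each $s$. They are bounded, uniformly in $\eps$, on $L^2(d\theta\,d\mu)$, on $C(\bar A)$ and on $W^{1,4}(A)$. If we regard $V_f$ as given, the right side is therefore a contraction on the mean zero functions in each of these spaces. Since $V_f$ is continuous, $f_j$ has a continuous extension to $\bar A$. Then $V_f\in W^{1,4}_{\rm loc}$ by \eqref{layer}, and so $f_j,\gamma_j\in W^{1,4}(A)$.

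Choose $\vartheta\in C_c^\infty(s_0,s_1)$ with $\vartheta=1$ on $\supp\mu$. Define $g$ by $g\circ\Phi_j=\vartheta(s)\gamma_j$, and by $g=0$ outside the sets $\Phi_j(A)$. Since $W^{1,4}\subset C^{1/2}$, the first assertion follows from \eqref{holder}.

The weak form of \eqref{euler} and the stationarity of $\omega_*$ give
\[
\dot q=\int\eta\,J\nabla\Psi\cdot\nabla g+\int\omega_*\,J\nabla G\eta\cdot\nabla g+\int\eta\,J\nabla G\eta\cdot\nabla g .
\]
By \eqref{gradPsi}, $(J\nabla\Psi\cdot\nabla g)\circ\Phi_j=\eps^{-2}\vartheta b_jf_j$. By the divergence theorem, the second integral equals
\[
\eps^{-2}\sum_j\ip{\gamma_j,\partial_\theta(G\eta\circ\Phi_j)}=-\eps^{-2}\int V_f\,\eta .
\]
So the first two integrals add up to $\int h\eta$, where $h=J\nabla\Psi\cdot\nabla g-\eps^{-2}V_f\in W^{1,4}_{\rm loc}$. By \eqref{adjeq} and \eqref{holder},
\[
\int h\eta=M\ip{\gamma,\zeta}+O(d^{3/2})=Mq+O(d^{3/2}).
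\]
Finally, $\eta$ is uniformly bounded, so $\|\nabla G\eta\|_{L^\infty}\le C\|\eta\|_{L^1}^{1/2}$. The third integral is thus at most $\|\eta\|_{L^{4/3}}\|\nabla G\eta\|_{L^\infty}\|\nabla g\|_{L^4}\le Cd^{5/4}$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonlinear}]
Consider a solution with admissible datum. While it lies in $\cR$, the value of $\Psi$ along a particle path in $D_{j,s_1}$ changes at the rate $\nabla\Psi\cdot J\nabla G\eta=O(d^{1/2})$. Since $\Psi_{j,s_2}>\Psi_{j,s_1}$, the solution stays in $\cR$ as long as $\int_0^td^{1/2}$ is smaller than a fixed constant. As long as $d$ is small too, Lemmas~\ref{lem:coercive} and~\ref{lem:q} and the conservation of $E$ give
\begin{equation}\label{closed}
|q|\le Cd,\qquad d\le C(|q|+d(0)),\qquad|\dot q-Mq|\le Cd^{5/4}.
\end{equation}

a) By \eqref{L1}, $d(0)\le C\delta^{1/2}$. Duhamel's formula, \eqref{lineargrowth} and \eqref{closed} yield
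\[
d(t)\le C_1(1+t)\Big(\delta^{1/2}+\int_0^td^{5/4}\Big).
\]
Suppose that $d(t')\le2C_1\delta^{1/2}(1+t')$ for $0\le t'\le t$, where $t\le\delta^{-1/20}$. Then
\[
\int_0^td^{5/4}\le C\delta^{5/8-9/80}=o(\delta^{1/2}),\qquad
\int_0^td^{1/2}\le C\delta^{1/4-3/40}=o(1).
\]
So the assumed bound improves and the smallness conditions persist. By continuity the bound holds up to time $\delta^{-1/20}$, and \eqref{L1} gives a).

b) Split $q=q_++q_-$ according to the eigenvalues of $M$ with positive and with nonpositive real part. For suitable Euclidean norms and some $a>0$,
\[
\frac d{dt}|q_+|\ge4a|q_+|-Cd^{5/4},\qquad\frac d{dt}|q_-|\le a|q_-|+Cd^{5/4}
\]
almost everywhere. Since $\cW^N$ is dense in $X$, the map $B\Pi:\cW^N\to\R^{2N}$ is onto. Choose $\zeta^0\in\cW^N$ such that $B\Pi\zeta^0$ is a nonzero vector of the unstable subspace. As initial datum take \eqref{ansatz} with the shapes $\xi+\delta\zeta^0$. It is admissible, with $d(0)\le C\delta$ and $q(0)=\delta B\Pi\zeta^0+O(\delta^{3/2})$.

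Fix a small $\rho>0$. As long as $|q_-|\le|q_+|$ and $|q_+(0)|\le|q_+|\le\rho$, we have $d\le C|q_+|$ by \eqref{closed}. Hence
\[
3a|q_+|\le\frac d{dt}|q_+|\le C|q_+|,\qquad\frac d{dt}|q_-|\le2a|q_+|,\qquad\int_0^td^{1/2}\le C\rho^{1/2}.
\]
All these conditions therefore persist until $|q_+|=\rho$. This happens at a time $t_\delta$ comparable to $|\log\delta|$, and
\begin{equation}\label{backward}
\|\omega(t_\delta-t)-\omega_*\|_{L^1}\le Ce^{-3at}\qquad\text{for }0\le t\le t_\delta .
\end{equation}

Suppose that, along a sequence $\delta\to0$, the distance of $\omega(t_\delta)$ from the rigid copies of $\omega_*$ tends to $0$. The supports are uniformly bounded, so a subsequence converges in $L^1$ to one such copy $\tilde\omega$. For this copy $|q_+|=\rho$, hence $\tilde\omega\ne\omega_*$. Solutions of \eqref{euler} depend continuously in $L^1$ on uniformly bounded data with uniformly bounded support. By \eqref{backward}, the solution through $\tilde\omega$ therefore tends to $\omega_*$ as $t\to-\infty$. But a rigid copy of $\omega_*$ moves periodically in the rotating frame. Thus $\tilde\omega=\omega_*$, a contradiction.
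\end{proof}

\end{document}
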